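# The Berestycki–Caffarelli–Nirenberg half-space conjecture for the Laplacian and the fractional Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s\le 1$ and let $f$ be any locally Lipschitz function. We prove that, in every dimension, a bounded nonnegative solution of $(-\Delta)^su=f(u)$ in a half-space with zero Dirichlet data depends only on the distance to the boundary. For $s=1$ this was conjectured by Berestycki, Caffarelli and Nirenberg in 1997. For $s<1$ it was conjectured by Barrios, Del Pezzo, García-Melián and Quaas. The main step is a universal slope bound for the level sets of monotone solutions, proved by an entropy estimate. We also settle the monotonicity problem for $s=1$ and $f(0)<0$, in all dimensions, for solutions bounded on slabs.

## 1. Introduction

Let $N\ge2$ and $n=N-1$. Write $x=(x',z)\in\mathbb R^n\times\mathbb R$, $\mathbb R^N_+=\{z>0\}$ and $\Sigma_\lambda=\{0<z<\lambda\}$. Throughout, $0<s\le1$ and $f:[0,\infty)\to\mathbb R$ is locally Lipschitz. We study

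$$(-\Delta)^su=f(u)\ \text{ in }\mathbb R^N_+,\qquad u\ge0,\qquad u=0\ \text{ in }\{z\le0\}.\tag{1.1}$$

Solutions are continuous in $\mathbb R^N$ and classical in $\mathbb R^N_+$.

### Previous results

**Symmetry for $s=1$.** Berestycki, Caffarelli and Nirenberg [7] conjectured that every bounded positive solution satisfies $f(\sup u)=0$ and depends only on $z$. To my knowledge, the best previous results are the following; see [8] for a recent account.

- The conjecture holds for $N=2$, and for $N=3$ if $f\in C^1$ and $f(0)\ge0$ [7].
- It holds for $N\le11$ if $f\in C^1$ is nonnegative, or is nonnegative up to some point and nonpositive afterwards (Dupaigne–Farina [13]).
- In all dimensions it was known only under structural assumptions on $f$. Two examples are that $f(t)t^{-(N+2)/(N-2)}$ is nonincreasing [5], and that $f$ is convex with $f(0)=0$ (Chen–Lin–Zou [11]; see Dupaigne–Sirakov–Souplet [14] for unbounded monotone solutions).

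**Monotonicity for $s=1$.** If $f(0)\ge0$, bounded positive solutions increase in $z$ [6, 7]. If $f(0)<0$ there may be periodic solutions, such as $1-\cos z$ for $f(u)=u-1$. Farina and Sciunzi [16] proved the alternative "monotone or periodic" for $N=2$. For $N\ge3$ there were only partial results, including the case $f(u)=u-1$ [12].

**The case $s<1$.** Barrios, Del Pezzo, García-Melián and Quaas [2] proved that bounded solutions are monotone when $f\in C^1$; see also [10]. In [3] they classified the one-dimensional solutions and conjectured that, for locally Lipschitz $f$, there are no other bounded positive solutions. For $f(u)=u^p$, Fall–Weth [15] and Quaas–Xia [19] excluded bounded positive solutions when $p$ is below the Sobolev exponent of $\mathbb R^{N-1}$. Liouville theorems for stable solutions enlarge this range, but do not cover all $p$ in high dimensions.

### New results

**Theorem 1.** *Let $N\ge2$, $0<s\le1$, and let $f$ be locally Lipschitz. Every bounded solution $u$ of (1.1) depends only on $z$. If $u\not\equiv0$, then one of the following holds.*

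1. *$u>0$ and $u_z>0$ in $\mathbb R^N_+$, and $f(\sup u)=0$.*
2. *$s=1$, $f(0)<0$, and $u$ is periodic for $z\ge0$.*

This proves both conjectures. Combining it with the one-dimensional theory in [3, Theorem 1.1 and Proposition 1.1] gives a complete list of solutions.

**Corollary 2.** *Let $0<s<1$ and $F(t)=\int_0^tf$. The map $u\mapsto\sup u$ is a bijection from the nontrivial bounded solutions of (1.1) onto*

$$\{M>0:\ f(M)=0\ \text{ and }\ F(t)<F(M)\text{ for all }t\in[0,M)\}.$$

*In particular, for $f(u)=u^p$ there is no nontrivial bounded solution, for any $p\ge1$ and any $N$.*

The next theorem is needed for Theorem 1, but does not require global boundedness.

**Theorem 3.** *Let $s=1$ and $f(0)<0$. Let $u$ be a solution of (1.1) that is bounded on every slab $\Sigma_\lambda$. Then either $u_z>0$ in $\mathbb R^N_+$, or $u=P(z)$ in $\mathbb R^N_+$, where $P$ is periodic and solves $-P''=f(P)$, $P(0)=P'(0)=0$.*

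The main step towards Theorem 1 is the following slope estimate.

**Proposition 4.** *There is $K=K(N,s)$ such that every bounded solution of (1.1) that is nondecreasing in $z$ satisfies*

$$u(x',z)\le u\big(\tilde x',\,z+K|x'-\tilde x'|\big)\qquad\text{for all }x',\tilde x'\in\mathbb R^n,\ z>0.$$

### The method

Take $s=1$. The quotient $\sigma=u_{x_1}/u_z$ solves $\operatorname{div}(u_z^2\nabla\sigma)=0$. This observation is the basis of [7] and of the probabilistic approach of [1]. The Liouville theorem applied to this equation in [7] requires low dimension.

We use in addition the relation $\partial_zu_{x_1}=\partial_{x_1}u_z$. It implies that $v=e^{-\lambda z}\sigma$ solves

$$-\operatorname{div}(u_z^2\nabla v)+\lambda^2u_z^2\,v=\lambda\,\partial_{x_1}\big(u_z^2e^{-\lambda z}\big),$$

and the right side does not contain $\sigma$. Hence $v$ is bounded by $\lambda$ times the weighted $L^1$ norm of the gradient of the resolvent kernel. For any weight with polynomial volume growth, an entropy argument bounds this quantity along a sequence $\lambda\to0$. This use of entropy is inspired by Nash [18] and by Benjamini, Duminil-Copin, Kozma and Yadin [4].

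Apart from standard linear theory, Theorem 1 relies on two published results.

**(A)** ([5] for $s=1$; [3, Theorem 1.2] for $s<1$.) *A bounded solution of (1.1) that is positive in $\mathbb R^N_+$ and satisfies $f(\sup u)=0$ depends only on $z$.*

**(B)** ([6, 7].) *If $s=1$ and $f(0)\ge0$, a bounded solution that is positive in $\mathbb R^N_+$ satisfies $u_z>0$ there.*

Sections 2 and 3 prove Proposition 4. Section 4 proves Theorem 3. Section 5 extends the monotonicity theorem of [2] to Lipschitz $f$, and Section 6 proves Theorem 1.

We fix a locally bounded Borel representative of $f'$.

## 2. The linearized equation

### A common setting

Let $u$ be a bounded solution. If $s=1$, put $\Omega=\Omega^*=\mathbb R^N_+$, $dm=dx$ and $U=u$. If $s<1$, put

$$\Omega=\mathbb R^N\times(0,\infty),\qquad\Omega^*=\Omega\cup(\mathbb R^N_+\times\{0\}),\qquad dm=y^{1-2s}\,dx\,dy,$$

and let $U$ be the Caffarelli–Silvestre extension [9]:

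$$U(x,y)=c_{N,s}\,y^{2s}\int_{\mathbb R^N}\frac{u(\xi)\,d\xi}{(|x-\xi|^2+y^2)^{(N+2s)/2}}.\tag{2.1}$$

In both cases $U$ is bounded and continuous on $\overline\Omega$, and it vanishes on $\overline\Omega\setminus\Omega^*$. We write $X$ for points of $\Omega$ and $B_R=\{|X|<R\}$.

For $W\in H^1_{\rm loc}(\Omega^*,m)$ we write $\mathcal LW=g$ if

$$\int_\Omega\nabla W\cdot\nabla\zeta\,dm=\kappa_s\int_{\mathbb R^N_+}g\,\zeta\,dx$$

for all $\zeta\in H^1(\Omega,m)$ with compact support in $\Omega^*$. Here $\kappa_1=1$. For $s<1$, $\kappa_s>0$ is the usual extension constant, and functions in $dx$-integrals are replaced by their traces on $\{y=0\}$. With this notation $\mathcal LU=f(u)$.

We use two standard facts. The first is the trace inequality, which is trivial for $s=1$:

$$\int_{\mathbb R^N_+}\zeta^2\,dx\le\varepsilon\int_\Omega|\nabla\zeta|^2dm+C_\varepsilon\int_\Omega\zeta^2dm.\tag{2.2}$$

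The second combines the Harnack inequality with the Hölder estimate (for $s<1$ see [17, Section 2]). If $W\ge0$ and $\mathcal LW=VW$ with $V$ bounded, then for every compact $Q\subset\Omega^*$,

$$\|W\|_{C^\alpha(Q)}\le C\inf_QW,\tag{2.3}$$

where $C$ and $\alpha>0$ depend only on $Q,N,s$ and $\|V\|_\infty$.

For the rest of Sections 2 and 3, assume that $u\not\equiv0$ is nondecreasing in $z$. Set

$$\phi=\partial_zU,\qquad\psi=\partial_1U,\qquad d=N+2-2s,$$

where $\partial_1=\partial_{x_1}$. Let $H_m$ be the closure of $C_c^\infty(\Omega^*)$ in $H^1(\Omega,m)$. A *cutoff* is a Lipschitz function on $\overline\Omega$ with bounded support.

**Lemma 5.**

*(a) $\int_{\Omega\cap B_R}|\nabla U|^2dm\le CR^d$ for $R\ge1$.*

*(b) With $V=f'(u)$ we have $\mathcal L\phi=V\phi$ and $\mathcal L\psi=V\psi$. The function $\phi$ is continuous and positive on $\Omega^*$, and $\eta\psi\in H_m$ for every cutoff $\eta$.*

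*(c) There is $C_0=C_0(N,s)\ge0$ such that $\psi\le C_0\phi$ in $\Omega\cap\{z\le0\}$.*

*Proof.* Suppose that $W$ is continuous on $\overline\Omega$, vanishes on $\overline\Omega\setminus\Omega^*$, and solves $\mathcal LW=g$ with $|g|\le A+L|W|$. Test with $\eta^2\operatorname{sgn}(W)(|W|-\varepsilon)^+$, which has compact support in $\Omega^*$. Using (2.2) and letting $\varepsilon\to0$, we obtain $\eta W\in H_m$ and

$$\int|\nabla(\eta W)|^2dm\le C\int(\eta^2+|\nabla\eta|^2)W^2dm+CA^2\int\eta^2dx,\tag{2.4}$$

with $C=C(N,s,L)$. If $\eta$ has compact support in $\Omega^*$, the boundary condition on $W$ is not needed. Taking $W=U$ gives (a).

Next apply (2.4), with $A=0$, to the difference quotients of $U$ in $x_1$. They vanish on $\overline\Omega\setminus\Omega^*$, and by (a) they are bounded in $L^2(m)$ on bounded sets. Weak compactness gives $\eta\psi\in H_m$. Difference quotients in $z$, with cutoffs supported in $\Omega^*$, give $\phi\in H^1_{\rm loc}(\Omega^*,m)$.

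The linearized equations follow by passing to the limit and using the chain rule $\nabla f(u)=f'(u)\nabla u$ a.e. Since $\phi\ge0$ and $\phi\not\equiv0$, (2.3) completes the proof of (b).

For $s=1$, (c) is vacuous and we take $C_0=0$. Let $s<1$ and $z\le0$. Differentiate (2.1) and write

$$\xi=(\xi',z+t),\qquad b^2=|\xi'-x'|^2+y^2,\qquad k_b(t)=(b^2+t^2)^{-(N+2s+2)/2}.$$

Only $t>0$ contributes. With the same constant $c>0$ in both formulas,

$$\phi=c\,y^{2s}\int_{\mathbb R^n}\int_0^\infty t\,u(\xi',z+t)\,k_b(t)\,dt\,d\xi',$$

$$|\psi|\le c\,y^{2s}\int_{\mathbb R^n}\int_0^\infty b\,u(\xi',z+t)\,k_b(t)\,dt\,d\xi'.$$

By scaling, the probability measure on $(0,\infty)$ proportional to $k_b\,dt$ has mean $b/C_0$, where $C_0=C_0(N,s)$. Both $t$ and $u(\xi',z+t)$ are nondecreasing in $t$. Chebyshev's integral inequality therefore gives $\int t\,u\,k_b\,dt\ge(b/C_0)\int u\,k_b\,dt$, which proves (c). ∎

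### The key identity

Put

$$\sigma=\psi/\phi,\qquad d\mu=\phi^2\,dm,\qquad\mathcal E_\lambda(v,h)=\int_\Omega(\nabla v\cdot\nabla h+\lambda^2vh)\,d\mu.$$

By Lemma 5(a),

$$\int_{\Omega\cap B_R}(1+\sigma^2)\,d\mu\le CR^d\qquad(R\ge1).\tag{2.5}$$

Let $\mathcal H$ be the closure of $C_c^\infty(\Omega^*)$ in $H^1(\Omega,\mu)$. It is stable under multiplication by cutoffs, and under $h\mapsto G(h)$ for Lipschitz $G$ with $G(0)=0$. Since $\phi$ is continuous and positive on $\Omega^*$, $\mathcal H$ contains every function in $H^1(\Omega,m)$ with compact support in $\Omega^*$.

**Lemma 6.** *We have $\eta\sigma\in\mathcal H$ for every cutoff $\eta$. For $\lambda>0$ and every $h\in\mathcal H$ with bounded support,*

$$\mathcal E_\lambda(e^{-\lambda z}\sigma,h)=-\lambda\int_\Omega e^{-\lambda z}\,\partial_1h\,d\mu.\tag{2.6}$$

*Proof.* For $\zeta\in C_c^\infty(\Omega^*)$, test the equation for $\phi$ with $\zeta^2/\phi$. Together with (2.2), this gives

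$$\int|\nabla(\zeta/\phi)|^2d\mu=\int|\nabla\zeta|^2dm-\kappa_s\int V\zeta^2dx\le C\|\zeta\|^2_{H^1(m)}.$$

So division by $\phi$ is a bounded map from $H_m$ to $\mathcal H$. Hence $\eta\sigma\in\mathcal H$.

Let $g\in C_c^\infty(\Omega^*)$. Test the equation for $\psi$ with $g\phi$, test the equation for $\phi$ with $g\psi$, and subtract:

$$\int\nabla\sigma\cdot\nabla g\,d\mu=0.\tag{2.7}$$

Since $\partial_z\psi=\partial_1\phi$, we also have

$$\phi^2\,(g\,\partial_z\sigma-\sigma\,\partial_zg+\partial_1g)=\partial_1(\phi^2g)-\partial_z(\phi\psi g).$$

The density of $m$ does not depend on $x_1$ or $z$. Therefore

$$\int(g\,\partial_z\sigma-\sigma\,\partial_zg+\partial_1g)\,d\mu=0.\tag{2.8}$$

Now let $h\in C_c^\infty(\Omega^*)$, $E=e^{-\lambda z}$ and $g=Eh$. Expanding both sides shows that

$$\nabla(E\sigma)\cdot\nabla h+\lambda^2E\sigma h+\lambda E\,\partial_1h=\nabla\sigma\cdot\nabla g+\lambda\,(g\,\partial_z\sigma-\sigma\,\partial_zg+\partial_1g).$$

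By (2.7) and (2.8), (2.6) holds for such $h$. The general case follows by density, after multiplying the approximating functions by a fixed smooth cutoff. ∎

## 3. The slope estimate

Fix $\chi\in C_c^\infty(\Omega\cap\{z>0\})$ with $\chi\ge0$ and $\int\chi\,d\mu=1$. For $R$ so large that $\operatorname{supp}\chi\subset B_{R/2}$, set

$$D_R=\Omega\cap B_R\cap\{z>0\},\qquad\mathcal H_R=\{h\in\mathcal H:\ h=0\text{ a.e. outside }D_R\}.$$

Gradients of functions in $\mathcal H_R$ also vanish a.e. outside $D_R$. For $\lambda>0$ let $h_\lambda\in\mathcal H_R$ be the solution of

$$\mathcal E_\lambda(h_\lambda,h)=\int\chi h\,d\mu\qquad\text{for all }h\in\mathcal H_R,$$

and define

$$G_R(\lambda)=\lambda\int|\nabla h_\lambda|\,d\mu.$$

**Lemma 7 (entropy estimate).**

$$\int_0^\infty G_R(\lambda)^2\,\frac{d\lambda}\lambda\le\pi\log\big(1+\|\chi\|_\infty\,\mu(D_R)\big).$$

*Proof.* The form $\int|\nabla h|^2d\mu$ with domain $\mathcal H_R$ is a densely defined closed Dirichlet form on $L^2(D_R,\mu)$. Let $p_t$ be its heat semigroup applied to $\chi$. Then

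$$0\le p_t\le\|\chi\|_\infty,\qquad\int p_t\,d\mu\le1,\qquad h_\lambda=\int_0^\infty e^{-\lambda^2t}p_t\,dt.$$

Put $\varepsilon=1/\mu(D_R)$ and $\Phi(p)=\int_0^p\log(1+r/\varepsilon)\,dr$. Then $0\le\Phi(p)\le p\log(1+p/\varepsilon)$. Since $\Phi'(p_t)\in\mathcal H_R$,

$$\frac d{dt}\int\Phi(p_t)\,d\mu=-I(t),\qquad\text{where }\ I(t)=\int\frac{|\nabla p_t|^2}{p_t+\varepsilon}\,d\mu.$$

Consequently

$$\int_0^\infty I(t)\,dt\le\int\Phi(\chi)\,d\mu\le\log\big(1+\|\chi\|_\infty\,\mu(D_R)\big).$$

Let $g(t)=\int|\nabla p_t|\,d\mu$. Because $\int_{D_R}(p_t+\varepsilon)\,d\mu\le2$, the Cauchy–Schwarz inequality gives $g^2\le2I$.

Since $\int_0^\infty\lambda t^{-1/2}e^{-\lambda^2t}dt=\sqrt\pi$, a second application of Cauchy–Schwarz gives

$$G_R(\lambda)^2\le\Big(\lambda\int_0^\infty e^{-\lambda^2t}g(t)\,dt\Big)^2\le\sqrt\pi\int_0^\infty\lambda\,t^{1/2}e^{-\lambda^2t}g(t)^2\,dt.$$

Integrate against $d\lambda/\lambda$ and use $\int_0^\infty t^{1/2}e^{-\lambda^2t}d\lambda=\sqrt\pi/2$. The result is at most $\frac\pi2\int_0^\infty g^2\,dt\le\pi\int_0^\infty I\,dt$. ∎

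**Proof of Proposition 4.** We may assume $u\not\equiv0$. The interval $[R^{-3/4},R^{-1/4}]$ has measure $\frac12\log R$ with respect to $d\lambda/\lambda$. By Lemma 7 and (2.5), it contains a number $\lambda=\lambda_R$ with

$$G_R(\lambda)^2\le2\pi d+o(1)\qquad\text{as }R\to\infty.\tag{3.1}$$

Let $v=e^{-\lambda z^+}\sigma$. Let $v_1\in\mathcal H_R$ be the solution of

$$\mathcal E_\lambda(v_1,h)=-\lambda\int_{D_R}e^{-\lambda z}\,\partial_1h\,d\mu\qquad\text{for all }h\in\mathcal H_R,\tag{3.2}$$

and put $v_0=v-v_1$. Since $v=e^{-\lambda z}\sigma$ in $D_R$, Lemma 6 gives

$$\mathcal E_\lambda(v_0,h)=0\qquad\text{for all }h\in\mathcal H_R.\tag{3.3}$$

*The term $v_1$.* We have $e^{-\lambda z}\le1$ in $D_R$. Taking $h=h_\lambda$ in (3.2) gives

$$\int\chi v_1\,d\mu=\mathcal E_\lambda(v_1,h_\lambda)\le G_R(\lambda).\tag{3.4}$$

Taking $h=v_1$ gives $\mathcal E_\lambda(v_1,v_1)\le\lambda^2\mu(D_R)$, so $\int v_1^2\,d\mu\le\mu(D_R)$. By (2.5) it follows that $\int_{D_R}v_0^2\,d\mu\le CR^d$.

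*The term $v_0$.* Put

$$k=(v_0-C_0)^+,\qquad\eta=\big(e^{\lambda(R-|X|)/2}-1\big)^+.$$

By Lemma 5(c), $k=0$ a.e. in $\Omega\cap\{z\le0\}$. Lemma 6 and the stability properties of $\mathcal H$ then show that $\eta^2k\in\mathcal H_R$. Use this function in (3.3). Since $v_0k\ge k^2$,

$$\int|\nabla(\eta k)|^2d\mu+\lambda^2\int\eta^2k^2d\mu\le\int k^2|\nabla\eta|^2d\mu.$$

In $B_R$ we have $|\nabla\eta|^2=\frac{\lambda^2}4(\eta+1)^2\le\frac{\lambda^2}2(\eta^2+1)$. Therefore

$$\int\eta^2k^2d\mu\le\int_{D_R}k^2d\mu\le CR^d.$$

On $\operatorname{supp}\chi$ we have $\eta\ge\exp(R^{1/4}/4)-1$. Hence $\int\chi k\,d\mu\to0$ as $R\to\infty$.

*Conclusion.* Since $v\le C_0+k+v_1$, (3.1) and (3.4) give

$$\int\chi\,e^{-\lambda_Rz}\sigma\,d\mu\le C_0+\sqrt{2\pi d}+o(1).$$

Let $R\to\infty$, so that $\lambda_R\to0$. We obtain

$$\int\chi\sigma\,d\mu\le K:=C_0+\sqrt{2\pi d}.$$

Since $\chi$ was arbitrary, $\partial_1U\le K\,\partial_zU$ in $\Omega\cap\{z>0\}$. The $x_1$-direction may be replaced by any horizontal direction, so $|\nabla_{x'}U|\le K\,\partial_zU$ there. Integrating along segments, and letting $y\to0$ if $s<1$, proves the proposition. ∎

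**Remark.** For $s=1$ the proof needs only local regularity and polynomial growth of the energy. If $u_z>0$ and $\int_{B_R\cap\mathbb R^N_+}|\nabla u|^2=O(R^d)$ for some $d>0$, it gives $|\nabla_{x'}u|\le\sqrt{2\pi d}\,u_z$. Some growth condition is necessary, both here and in Theorem 1, because $u=ze^{x_1}$ solves (1.1) with $f(u)=-u$.

## 4. Proof of Theorem 3

In this section $s=1$, $f(0)<0$, and constants may depend on $u$ and $f$. By elliptic estimates, $u$ is bounded in $C^{2,\alpha}$ on each closed slab.

### Step 1. Moving planes

Set $w_\lambda(x',z)=u(x',2\lambda-z)-u(x',z)$. In $\Sigma_\lambda$ this function solves a linear equation with bounded zero-order coefficient, and it is nonnegative on $\partial\Sigma_\lambda$. By the maximum principle for bounded functions in narrow slabs,

$$\ell=\sup\{\lambda>0:\ w_t\ge0\text{ in }\Sigma_t\text{ for all }t\in(0,\lambda]\}\tag{4.1}$$

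is positive, and $u_z\ge0$ in $\Sigma_\ell$. Note that $u\not\equiv0$, since $f(0)\ne0$. If $\ell=\infty$, the strong maximum principle therefore gives $u_z>0$.

Assume from now on that $\ell<\infty$. Put

$$w=w_\ell,\qquad\beta(x')=w(x',\ell/2).$$

Then $w\ge0$ in $\Sigma_\ell$. For $r>0$ and $0<\tau<\ell/2$, the Harnack inequality gives

$$C_{r,\tau}^{-1}\beta(x')\le w(y',z)\le C_{r,\tau}\beta(x')\qquad\text{if }|x'-y'|\le r,\ \ \tau\le z\le\ell-\tau.\tag{4.2}$$

The Hopf barrier then gives $c_0>0$ such that

$$u_z(x',\ell)=-\tfrac12w_z(x',\ell)\ge c_0\,\beta(x')\qquad\text{for all }x'.\tag{4.3}$$

We claim that $\inf\beta=0$. Otherwise, fix a small $\tau$. By (4.2) and uniform continuity, $w_\lambda\ge0$ in $\{\tau\le z\le\ell-\tau\}$ for all $\lambda$ slightly larger than $\ell$. The maximum principle in the two remaining narrow slabs gives $w_\lambda\ge0$ in $\Sigma_\lambda$, contrary to (4.1).

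### Step 2. The periodic profile

Suppose $\beta(x_j')\to0$. A subsequence of $u(x_j'+\cdot,\cdot)$ converges in $C^2_{\rm loc}(\overline{\mathbb R^N_+})$ to a solution $\bar u\ge0$. By (4.2), $\bar u$ is symmetric about $z=\ell$ in $\Sigma_{2\ell}$.

Thus $\bar u=0$ on $\{z=2\ell\}$, and $\nabla\bar u=0$ there because $\bar u\ge0$. By symmetry, $\nabla\bar u=0$ on $\{z=0\}$ too. Unique continuation, applied to the difference between $\bar u$ and any horizontal translate, shows that $\bar u=P(z)$, where

$$-P''=f(P),\qquad P(0)=P'(0)=0.$$

This determines $P$, so the whole sequence converges. The function $P$ is $2\ell$-periodic, symmetric about $\ell$, and nondecreasing on $[0,\ell]$.

If $\beta$ vanishes somewhere, a constant sequence gives $u=P$, and the theorem holds. **We assume $\beta>0$ everywhere and derive a contradiction.**

Let $q=f'(P)$. The function $P'$ solves $\varphi''+q\varphi=0$. It is nontrivial because $P''(0)=-f(0)>0$, so its zeros are simple. Hence

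$$P'>0\text{ in }(0,\ell),\qquad P'(0)=P'(\ell)=0,\qquad P''(0)>0>P''(\ell).\tag{4.4}$$

In particular, the first Dirichlet eigenvalue of $T=-\partial_z^2-q$ on $(0,\ell)$ is $0$.

Put $\xi=u-P$. Then $\Delta w+aw=0$ and $\Delta\xi+b\xi=0$, where

$$a=\int_0^1f'(u+tw)\,dt,\qquad b=\int_0^1f'(P+t\xi)\,dt.$$

The function $e(x')=\int_0^\ell(|a-q|+|b-q|)\,dz$ is bounded, and

$$e(x')\to0\quad\text{as }\beta(x')\to0.\tag{4.5}$$

To see this, suppose $g_j\to P$ in $C^1([0,\ell])$. On compact subintervals of $(0,\ell)$, the derivatives $g_j'$ are eventually bounded below by a positive constant. Approximating $f'$ in $L^1$ by continuous functions and changing variables gives $f'(g_j)\to f'(P)$ in $L^1(0,\ell)$. Now (4.5) follows from the convergence to $P$ proved above and dominated convergence in $t$.

### Step 3. The function $\beta$ varies subexponentially

We show that for every $\varepsilon>0$,

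$$\beta(y')\le C_\varepsilon\,e^{\varepsilon|x'-y'|}\beta(x')\qquad\text{for all }x',y'\in\mathbb R^n.\tag{4.6}$$

Choose $\tau$ so small that the first Dirichlet eigenvalue $\nu$ of $T$ on $(\tau,\ell-\tau)$ is at most $\varepsilon^2/4$. Let $\varphi>0$ be the eigenfunction, and put

$$B(x')=\int_\tau^{\ell-\tau}w\varphi\,dz.$$

By (4.2), $B$ is comparable to $\beta$. Integration by parts gives

$$\Delta B=\big[w\varphi'\big]_\tau^{\ell-\tau}+\int_\tau^{\ell-\tau}(\nu+q-a)\,w\varphi\,dz\le\big(\nu+Ce(x')\big)B.$$

By (4.5), there is $\delta>0$ such that $\Delta B\le\frac12\varepsilon^2B$ wherever $B\le\delta$.

Let $r_0=2n/\varepsilon$. By (4.2) and the boundedness of $\beta$, there is $\gamma>0$ such that $\gamma\beta(y')\le\min\{\delta,B(x')\}$ whenever $|x'-y'|\le r_0$. Fix $y'$ and set

$$S(x')=\gamma\,\beta(y')\,e^{-\varepsilon|x'-y'|}.$$

Then $\Delta S\ge\frac12\varepsilon^2S$ for $|x'-y'|\ge r_0$, and $S\to0$ at infinity.

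If $B-S$ were negative somewhere, it would attain a negative minimum at a point with $|x'-y'|>r_0$ and $B<\delta$. At that point $\Delta(B-S)\le\frac12\varepsilon^2(B-S)<0$, which is impossible. So $B\ge S$, which proves (4.6).

### Step 4. The function $\beta$ controls $u-P$

Let $\omega(x')=\max_{0\le z\le3\ell/2}|\xi(x',z)|$. We claim that

$$\omega\le C\beta\quad\text{in }\mathbb R^n.\tag{4.7}$$

Suppose that $\rho=\omega/\beta$ is unbounded. Since $\omega$ is bounded, (4.6) shows that $\rho$ grows subexponentially. So $\rho(x')e^{-|x'|/j}$ attains its maximum at some point $x_j'$. Then

$$\rho(x_j')\to\infty,\qquad\beta(x_j')\to0,\qquad\rho(x_j'+y')\le e^{|y'|/j}\rho(x_j').$$

Define $\xi_j(y',z)=\xi(x_j'+y',z)/\omega(x_j')$. By (4.6),

$$|\xi_j(y',z)|\le C_\varepsilon\,e^{(\varepsilon+1/j)|y'|}\qquad\text{for }0\le z\le3\ell/2.$$

By the symmetry of $P$ and (4.2),

$$\xi_j(y',2\ell-z)-\xi_j(y',z)=\frac{w(x_j'+y',z)}{\omega(x_j')}\longrightarrow0\tag{4.8}$$

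locally uniformly in $\Sigma_\ell$. In particular, the sequence $\xi_j$ is locally bounded in $\mathbb R^n\times[0,2\ell)$.

By $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$ on this set to a function $\Xi$. By (4.8), $\Xi$ is symmetric about $z=\ell$. Since $\max_{[0,3\ell/2]}|\Xi(0,\cdot)|=1$, we have $\Xi\not\equiv0$ in $\Sigma_\ell$. Moreover $\Xi$ grows subexponentially in $y'$. By (4.5) and the inequality $u_z(\cdot,0)\ge0$,

$$\Delta\Xi+q\,\Xi=0\ \text{ in }\Sigma_\ell,\qquad\Xi(\cdot,0)=0,\qquad\Xi_z(\cdot,\ell)=0,\qquad\Xi_z(\cdot,0)\ge0.$$

Let $\nu_0<\nu_1<\cdots$ be the eigenvalues of $T$ with boundary conditions $\varphi(0)=\varphi'(\ell)=0$. Let $\varphi_k$ be orthonormal eigenfunctions, with $\varphi_0'(0)>0$.

The Dirichlet form domain has codimension one in the form domain of this problem. So the min-max principle gives $\nu_0\le0\le\nu_1$. Zero is not an eigenvalue: a solution of $T\varphi=0$ with $\varphi(0)=0$ is a multiple of $P'$, and $P''(\ell)\ne0$. Hence $\nu_0<0<\nu_1$.

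The coefficients $A_k(y')=\int_0^\ell\Xi\,\varphi_k\,dz$ grow subexponentially and solve $\Delta A_k=\nu_kA_k$ in $\mathbb R^n$. For $k\ge1$, comparison with small multiples of $\sum_i\cosh(\sqrt{\nu_k}\,y_i)$ gives $A_k=0$. Thus $\Xi=A_0\varphi_0$.

The condition $\Xi_z(\cdot,0)\ge0$ now gives $A_0\ge0$. But a nonnegative entire solution of $-\Delta A_0=|\nu_0|A_0$ vanishes, as one sees by testing with the first Dirichlet eigenfunction of a large ball. So $\Xi\equiv0$, a contradiction. This proves (4.7).

### Step 5. The contradiction

Let $Y$ solve $Y''+qY=0$ with $Y(\ell)=1$ and $Y'(\ell)=0$. The Wronskian $YP''-Y'P'$ is constant, so (4.4) gives

$$Y(0)=P''(\ell)/P''(0)<0.$$

Put $Z(x')=\int_0^\ell\xi\,Y\,dz$. This function is bounded in $C^2(\mathbb R^n)$, and $|Z|\le C\beta$ by (4.7). Integration by parts gives

$$-\Delta Z=u_z(x',\ell)-Y(0)\,u_z(x',0)+\int_0^\ell(b-q)\,\xi\,Y\,dz.$$

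The middle term is nonnegative. By (4.3) and (4.7),

$$-\Delta Z\ge\big(c_0-Ce(x')\big)\beta.$$

Choose $x_j'$ with $\beta(x_j')\to0$. Multiply by $\eta_j=\exp\big(-\sqrt{1+\varepsilon^2|x'-x_j'|^2}\,\big)$, which satisfies $|\Delta\eta_j|\le C\varepsilon^2\eta_j$, and integrate by parts. For a fixed small $\varepsilon$ we get

$$\frac{c_0}2\int\eta_j\,\beta\,dx'\le C\int\eta_j\,e(x')\,\beta\,dx'.$$

Divide by $\beta(x_j')$. By (4.2), the left side stays above a positive constant. By (4.5), (4.6) with $\varepsilon/2$, and dominated convergence, the right side tends to $0$. This contradiction proves Theorem 3. ∎

## 5. Monotonicity for $s<1$ and Lipschitz $f$

For $f\in C^1$ the next result is contained in [2, Theorem 1]. The conjecture in [3] concerns Lipschitz $f$, so we give a proof in that generality. The truncation in Step 1 is the one used in [2].

**Proposition 8.** *If $0<s<1$, every bounded solution of (1.1) is nondecreasing in $z$.*

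*Proof.* Let $J(x)=c\,|x|^{-N-2s}$ be the kernel of $(-\Delta)^s$, and let $L$ be the Lipschitz constant of $f$ on $[0,\sup u]$. Write $x^\lambda=(x',2\lambda-z)$ and $w_\lambda(x)=u(x^\lambda)-u(x)$. Then $w_\lambda\ge0$ in $\{z\le0\}$, and $|(-\Delta)^sw_\lambda|\le L|w_\lambda|$ in $\Sigma_\lambda$.

*Step 1. Narrow sets.* We show that there is $\delta>0$ with the following property. If $\{w_\lambda<0\}\cap\Sigma_\lambda\subset\mathbb R^n\times I$ for a set $I$ of measure at most $3\delta$, then $w_\lambda\ge0$ in $\Sigma_\lambda$.

Let $v=w_\lambda^-\mathbf 1_{\{z<\lambda\}}$. Near any point $x$ with $v(x)>0$, the function $w_\lambda+v$ vanishes. By antisymmetry,

$$-(-\Delta)^s(w_\lambda+v)(x)\ge\int_{\{\xi_N<\lambda\}}w_\lambda^+(\xi)\big(J(x-\xi)-J(x-\xi^\lambda)\big)\,d\xi\ge0.$$

Hence $(-\Delta)^sv\le Lv$ in $\{v>0\}$.

Suppose $\sup v>0$. Let $\theta=\log(1+|x'|^2)$, so that $|\nabla\theta|\le1$ and $(-\Delta)^s\theta$ is bounded. Let $x_\varepsilon$ maximize $v-\varepsilon\theta$. Then $v(x_\varepsilon)\to\sup v$ as $\varepsilon\to0$. With $r=C_N\delta$, the function $v$ vanishes on at least half of $B_r(x_\varepsilon)$. Therefore, for small $\varepsilon$,

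$$Lv(x_\varepsilon)+C\varepsilon\ge(-\Delta)^s(v-\varepsilon\theta)(x_\varepsilon)\ge c\,r^{-2s}\big(v(x_\varepsilon)-\varepsilon r\big).$$

Letting $\varepsilon\to0$ gives $L\ge cr^{-2s}$, which is false for small $\delta$.

In particular, the number $\ell$ defined by (4.1) is positive. Suppose $\ell<\infty$. Decrease $\delta$ so that $\delta<\min\{\ell/2,1\}$, and let $S=\{\delta\le z\le\ell-\delta\}$.

*Step 2. A lower bound.* Let $Q_R(x')=\{\xi:|\xi'-x'|<R,\ 2\ell<\xi_N<2\ell+R\}$. We claim that

$$\int_{Q_R(x')}u\le C_R\,w_\ell(x)\qquad\text{for all }x\in S,\ R>0.\tag{5.1}$$

Let $\zeta$ be a translate of a fixed smooth function, with $0\le\zeta\le1$, $\zeta(x)=1$ and support in $B_{\delta/2}(x)$. Let $t\in[0,w_\ell(x)]$ be the largest number such that $w_\ell\ge t\zeta$ in $\overline{B_{\delta/2}(x)}$. Equality holds at some point $\bar x$ of this closed ball.

The function $W(\xi)=w_\ell(\xi)-t\zeta(\xi)+t\zeta(\xi^\ell)$ is antisymmetric, nonnegative in $\{\xi_N<\ell\}$, and zero at $\bar x$. So

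$$\int_{\{\xi_N<\ell\}}W(\xi)\big(J(\bar x-\xi)-J(\bar x-\xi^\ell)\big)\,d\xi=-(-\Delta)^sW(\bar x)\le Ct.$$

Since $W(\xi)=u(\xi^\ell)$ for $\xi_N<0$, (5.1) follows.

*Step 3. The plane moves further.* We claim that for some $C,\alpha>0$,

$$|w_\lambda-w_\ell|\le C(\lambda-\ell)^\alpha\,w_\ell\quad\text{in }S,\qquad\text{for }\ell\le\lambda\le\ell+\delta.\tag{5.2}$$

If $f(0)=0$, then $\mathcal LU=VU$ with $|V|\le L$. Apply (2.3) to the horizontal translates of $U$ on the set $\{|\xi'|\le1,\ \ell\le\xi_N\le2\ell+2,\ y=0\}$. This bounds the left side of (5.2) at $x$ by $C(\lambda-\ell)^\alpha\int_{Q_1(x')}u$. Now use (5.1).

If $f(0)\ne0$, then by interior Hölder estimates it suffices to show that $\inf_Sw_\ell>0$. Suppose not. By (5.1), some horizontal translates of $u$ converge locally uniformly in $\mathbb R^N_+$ to a bounded solution $\bar u$ of the equation that vanishes outside $\Sigma_{2\ell}$. Then $f(0)=(-\Delta)^s\bar u(0,z)$ for all $z>2\ell$. The right side tends to $0$ as $z\to\infty$, a contradiction. This proves (5.2).

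By (5.2), $w_\lambda\ge0$ in $S$ for all $\lambda$ slightly larger than $\ell$. Step 1 then gives $w_\lambda\ge0$ in $\Sigma_\lambda$, contrary to the definition of $\ell$. Hence $\ell=\infty$. ∎

## 6. Proof of Theorem 1

Let $u\not\equiv0$ be a bounded solution, and suppose that alternative 2 does not hold with $u=P(z)$. Then $u$ is nondecreasing in $z$:

- for $s<1$, by Proposition 8;
- for $s=1$ and $f(0)<0$, by Theorem 3;
- for $s=1$ and $f(0)\ge0$, by the strong maximum principle and (B).

By Lemma 5(b), $u_z>0$ in $\mathbb R^N_+$, and so $u>0$ there.

Let $M=\sup u$. By Proposition 4, for every $\tilde x'$ and every $(x',z)\in\mathbb R^N_+$,

$$u(x',z)\le\lim_{t\to\infty}u(\tilde x',t).$$

So this limit equals $M$ for every $\tilde x'$. The translates $u(x',z+j)$ therefore converge to the constant $M$, pointwise and boundedly in $\mathbb R^N$. Passing to the limit in the distributional form of the equation gives $f(M)=0$. By (A), $u$ depends only on $z$. ∎
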